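\documentclass[letterpaper, 11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\sect}[1]{\bigskip\noindent{\large\bf #1}\par\smallskip\noindent}
\newcommand{\stmt}[1]{\smallskip{\bf #1 \ }}
\newcommand{\done}{\hfill$\Box$\par\smallskip}

\begin{document}

\begin{center}
{\Large\bf Hard Binary Examples for Sum-of-Squares with\\[0.3cm]
Application to Model RB, Coloring and Max-Cut}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
\noindent{\small{\bf Abstract.} This paper proves linear and nearly linear lower bounds on the sum-of-squares (SoS) degree of sparse random problems whose constraints have two variables. First, it is shown that almost all instances of binary Model RB/RD need SoS refutations of degree $n^{1-o(1)}$, for every choice of the parameters. Then the same construction shows that SoS needs degree $\Omega(n)$ to refute the $q$-colorability of a random $\Delta$-regular graph whenever $\Delta\le(q-1)^2$. This is within a factor of four of the value of $\Delta$ at which degree two suffices. Finally, an asymptotically optimal bound is obtained for Max-Cut: on random $\Delta$-regular graphs, SoS of degree $\Omega(n)$ has value $\frac12+\frac{1-o_\Delta(1)}{\sqrt\Delta}$, and so does no better than the eigenvalue bound. The proofs use neither pseudo-calibration nor matrix norm estimates. They run a local sampling procedure in which the inputs of each step are only required to be pairwise independent.}
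\end{quotation}

\sect{1. Introduction}
Model RB was introduced by Xu and Li [24] as a random constraint satisfaction problem (CSP) whose threshold can be located exactly. In [25] they proved that its instances are exponentially hard for tree-like resolution, and proposed planting a solution in it to obtain hard satisfiable instances. The benchmarks generated in this way have binary constraints [23, 25]. A resolution bound, however, says nothing about spectral and semidefinite algorithms, which are the most successful tools against planted and random binary problems. The standard way to rule these out is a degree lower bound for the sum-of-squares (SoS) hierarchy.

For constraints on three or more variables such bounds are well understood. Grigoriev [13] and Schoenebeck [21] proved that random 3-XOR and 3-SAT need linear degree. After work of Benabbas et al.\ [5] and Barak, Chan and Kothari [4], Kothari et al.\ [16] extended this to every predicate that supports a pairwise uniform distribution. No nontrivial binary constraint has this property, and much less is known in the binary case. For coloring random regular graphs, Banks, Kleinberg and Moore [3] analyzed degree two. For Max-Cut on these graphs, Mohanty, Raghavendra and Xu [18] reached degree four. For independent sets in random graphs of large constant average degree $\Delta$, Kothari, Potechin and Xu [17] treated every constant degree $D$, with a pseudo-solution of size about $n/(\sqrt\Delta D^4)$. Growing degrees have been reached on denser inputs [11, 14, 19], and linear degree is known for coloring in polynomial calculus [6]. Evidence from planted models [2] suggests that SoS should remain weak up to almost linear degree. This leaves the following question: {\em are sparse random binary CSPs, like random 3-SAT, hard for SoS at linear or nearly linear degree?}

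In this paper we answer the question positively for three problems. Binary Model RB/RD needs degree $n^{1-o(1)}$ (Theorem 2). Refuting the $q$-colorability of a random $\Delta$-regular graph needs degree $\Omega(n)$ if $\Delta\le(q-1)^2$ (Theorem 4). For Max-Cut, degree $\Omega(n)$ does not improve the leading constant of the eigenvalue bound as $\Delta\to\infty$ (Theorem 5). To the best of our knowledge, these are the first SoS lower bounds of degree $n^{1-o(1)}$ for any of these random problems.

The idea is to imitate a greedy algorithm. Such an algorithm fails when the earlier neighbors of a variable leave it no value. A pseudo-distribution may pretend that this never happens, provided that those neighbors still look pairwise independent. Thus pairwise independence is required of the neighbors of a variable, and not of the two variables in a constraint. The use of closures and local orthogonalization comes from [1, 4, 5, 16]. Ordering vertices by a proper coloring, to keep monotone paths short, comes from Romero and Tun\c{c}el [20] and Conneryd et al.\ [6]. Section 5 builds spins from martingale increments, as do the local algorithms of El Alaoui, Montanari and Sellke [8]. The martingale used there is a discrete form of the parabolic Az\'ema martingale [9].

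\sect{2. Model RB/RD and Pseudo-Expectations}
Fix constants $\alpha,r>0$ and $0<p<1$. An instance of binary {\bf Model RB} has $n$ variables, each with a domain of size $d=n^\alpha$, and $rn\ln n$ constraints. Each constraint independently picks two distinct variables and forbids a uniformly random set of $pd^2$ pairs of values. In {\bf Model RD} each pair of values is forbidden independently with probability $p$. Non-integer sizes are rounded, and {\it almost surely} means with probability tending to 1 as $n\to\infty$.

\stmt{Theorem 1}(Xu and Li [24, 25]) Let $\alpha>\frac12$, $p\le\frac12$ and $r_{cr}=-\alpha/\ln(1-p)$. An instance of binary Model RB/RD is almost surely satisfiable if $r<r_{cr}$ and almost surely unsatisfiable if $r>r_{cr}$.

\stmt{Definition 1}A {\it $D$-junta} is a real function of at most $D$ variables. A {\it pseudo-expectation of degree $D$} is a linear functional $\pE$ on the span of the $D$-juntas such that $\pE1=1$, and $\pE f^2\ge0$ for every $f$ in the span of the $\lfloor D/2\rfloor$-juntas. It {\it satisfies} a CSP if $\pE g=0$ whenever $g$ is a function of at most $D$ variables that vanishes on all assignments obeying the constraints among these variables.

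\smallskip
Such a functional rules out SoS refutations of degree $D$ in the direct encoding of [25], and in any other encoding whose Boolean variables each depend on one CSP variable.

\stmt{Definition 2}A {\it weighted order} is a finite partially ordered set of {\it nodes}. Each node $a$ has a variable $x_a$ with finite range and a weight $\phi_a\ge0$, which is a function of the variables $x_b$ with $b\le a$. We write $\dn S$ for the down-set generated by $S$. For a down-set $U$, put $W_U=\prod_{a\in U}\phi_a$. For down-sets $X\subseteq V$, we say that $V$ {\it reduces to} $X$ if summing $W_V$ over the variables of $V\setminus X$ gives $W_X$.

\smallskip
The next lemma is the only place where positivity has to be checked. A sum $\sum W_Uf$ is taken over all values of the variables of $U$.

\stmt{Lemma 1}Let $\F$ be a family of down-sets that contains $\emptyset$ and is closed under intersection. Suppose that

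(i) every set of at most $D$ nodes is contained in a member of $\F$;

(ii) $U\cup T\cup U'$ reduces to $U\cup T$ for all $U,T,U'\in\F$.

\noindent Then there is a pseudo-expectation of degree $D$ with $\pE f=\sum W_Uf$ for every $D$-junta $f$ and every $U\in\F$ containing its variables.

{\bf Proof:} By (ii), $U\cup T$ reduces to $U$ and to $T$. So $\sum W_Uf$ does not depend on the choice of $U$, and $\pE1=1$. Every junta expands in a fixed monomial basis using only its own variables, so $\pE$ extends linearly.

Let $H_U$ be the space of functions of the variables of $U$. For $f\in H_U$ and $g\in H_T$, with $U,T\in\F$, put $\langle f,g\rangle=\sum W_{U\cup T}fg$. By (ii), this value is unchanged if $U$ or $T$ is enlarged within $\F$. It equals $\pE[fg]$ when $f$ and $g$ are $\lfloor D/2\rfloor$-juntas: take $U'\in\F$ containing the variables of both, and reduce $U\cup T\cup U'$ in two ways.

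The form is positive semidefinite on each $H_U$. Let $H_U^0$ consist of the elements of $H_U$ that are orthogonal to $H_{U'}$ for every $U'\in\F$ with $U'\subsetneq U$. By induction, every element of $H_U$ is a sum of elements of the spaces $H^0_{U'}$ with $U'\subseteq U$. Now let $f\in H_U^0$ and $g\in H_T^0$ with $U\ne T$, say $U\not\subseteq T$. Then
\[
\langle f,g\rangle=\sum W_U\,f\,g',\qquad g'=\sum_{x_{T\setminus U}}g\prod_{a\in T\setminus U}\phi_a .
\]
Since $T$ is a down-set, $g'\in H_{U\cap T}$. As $U\cap T$ is a member of $\F$ properly contained in $U$, we get $\langle f,g\rangle=0$. Hence, if $f$ is a sum of $\lfloor D/2\rfloor$-juntas and we decompose it as $\sum_Uf_U$ with $f_U\in H^0_U$, then $\pE f^2=\sum_U\langle f_U,f_U\rangle\ge0$. \done

To verify (ii) we need a fact about graphs. The {\it excess} $\ex(\Gamma)$ of a graph is its number of edges minus its number of vertices. The excess of a vertex set is that of the subgraph it induces. A {\it fork} is a vertex of degree at least 3. A walk is {\it non-backtracking} if it never uses the same edge twice in succession.

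\stmt{Lemma 2}Let $\Gamma$ be a graph with $b$ forks and at least one fork in every component, and let each leaf be red or blue. Suppose that no non-backtracking walk of positive length with at most 8 visits to forks starts and ends at leaves of one color (possibly the same leaf). Then $\ex(\Gamma)\ge b/4$.

{\bf Proof:} For a leaf $z$, let $P(z)$ be the set of forks that can be reached from $z$ by a path containing at most 4 forks. If $|P(z)|\le3$, the component of $z$ has at most 3 forks. It then has no cycle, since we could walk from $z$ around the cycle and back with at most 6 visits to forks. So it is a tree with at least three leaves. Two of them have the same color, which is impossible. Thus $|P(z)|\ge4$.

For distinct leaves of one color the sets $P(z)$ are disjoint, as otherwise a path with at most 7 forks would join them. So there are at most $b/2$ leaves, and $2\,\ex(\Gamma)=\sum_v(\deg v-2)\ge b/2$. \done

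\sect{3. Sum-of-Squares Lower Bounds for Model RB/RD}
The goal of this section is the following result.

\stmt{Theorem 2}For all constants $\alpha,r>0$ and $0<p<1$, an instance of binary Model RB/RD is almost surely satisfied by a pseudo-expectation of degree $n^{1-o(1)}$.

\smallskip
We derive it from a deterministic statement. Orient the constraint graph acyclically. If there is an arc $u\to v$, call $u$ a {\it parent} of $v$ and $v$ a {\it child} of $u$. Order the vertices so that $\dn v$ consists of $v$ and its ancestors.

\stmt{Definition 3}A {\it star distribution} at $v$ is a distribution of values for $v$ and its parents with three properties. All constraints between $v$ and its parents hold. Each single value is uniform. The values of any two parents are independent.

\stmt{Theorem 3}Let a binary CSP with domain size $d$ have an acyclically oriented constraint graph. Suppose that every vertex has a star distribution, and that
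\begin{equation}\label{sparse}
\ex(\dn S)\le|S|/16\qquad\text{whenever }|S|\le s_0 .
\end{equation}
Then the CSP is satisfied by a pseudo-expectation of degree $D=\lfloor s_0/400\rfloor$.

{\bf Proof:} If $v$ has $j$ parents and star distribution $\mu_v$, put $\phi_v=d^{\,j}\mu_v$. Then $W_U$ vanishes on every assignment that violates a constraint inside $U$, so it suffices to apply Lemma 1.

A {\it peak} of a walk is a position whose predecessor and successor are both parents of the current vertex. A {\it bridge} over a down-set $U$ is a non-backtracking walk with at most 8 peaks, both ends in $U$, and a nonempty interior disjoint from $U$. Let $\F$ consist of the down-sets that have no bridge and are contained in some $\dn S$ with $|S|\le25D$. A bridge over $U\cap T$ contains a bridge over $U$ or over $T$. So $\F$ is closed under intersection.

{\it Condition (i).} Let $1\le|S|\le D$. Start from $\dn S$, whose excess is at least $-|S|$. As long as there is a bridge, add it together with its ancestors. Each step needs at most 8 new generators, namely the peaks. It also raises the excess by at least 1: the bridge brings more edges than vertices, and each further ancestor brings an arc to a child. After $3|S|$ steps we would have at most $25|S|$ generators and excess at least $2|S|$, contrary to (\ref{sparse}). So the process stops earlier, at a member of $\F$.

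{\it Condition (ii).} Let $X=U\cup T$ with $U,T\in\F$. Let $V\supsetneq X$ be a down-set contained in $\dn S'$, where $|S'|\le75D$. We find a maximal vertex $a$ of $V$, outside $X$, whose deletion does not change the sum of $W_V$ over the variables outside $X$. Induction on $|V|$ then shows that $V$ reduces to $X$.

Put $Y=V\setminus X$, and let $A$ be the set of vertices of $Y$ with no child in $V$. Take the graph induced on $Y$. For each arc $z\to y$ with $z\in X$ and $y\in Y$, attach a new leaf to $y$, red if $z\in U$ and blue otherwise. Then repeatedly delete any uncolored vertex whose only remaining edge leads to a child. Call the result $\Gamma$. All of $A$ survives. Every other surviving uncolored vertex keeps the edges to its children in $V$ and has degree at least 2.

Suppose that some $a\in A$ has degree at most 2 in $\Gamma$. If $a$ lost its edge to a parent $u$, then $\dn u$ is a tree inside $Y$, joined to the rest of $V$ only by the arc $u\to a$. Summing the weights of this tree from its sources towards $u$ shows that they form a probability distribution in which $x_u$ is uniform. So all but at most two parents of $a$ can be summed out as independent uniform variables. By Definition 3, summing $\phi_a$ over $x_a$ then gives 1, whatever the values of the remaining parents. Hence $a$ can be deleted.

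Otherwise every vertex of $A$ is a fork of $\Gamma$. A vertex outside $A$ with edges to two parents also has an edge to a child. So all peaks of a walk in $\Gamma$ are forks. A walk between red leaves as in Lemma 2 would therefore give a bridge over $U$, and one between blue leaves would give a bridge over $T$. Lemma 2 now yields $\ex(\Gamma)\ge|A|/4$. Removing the leaves does not change the excess, and adding the remaining ancestors of $A$ does not lower it. Thus $\ex(\dn A)\ge|A|/4$, and (\ref{sparse}) forces $|A|>s_0$. But the excess of a subgraph of $\dn S'$ is at most the cycle rank of $\dn S'$, which is at most $\ex(\dn S')+|S'|\le80D<s_0/4$. This is a contradiction. \done

The constraint graph of Model RB/RD has logarithmic average degree, so the orientation must be chosen with care. The following lemma is proved in the appendix.

\stmt{Lemma 3}Let $\Delta=C\ln n$ with $C>0$ constant. Almost surely, $G(n,\Delta/n)$ has an acyclic orientation satisfying (\ref{sparse}) with $s_0=n^{1-o(1)}$.

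\smallskip
Take $C=3r$. We may couple the constraint graph so that almost surely it is a subgraph of $G(n,\Delta/n)$, and we put trivial constraints on the extra edges. Almost surely all degrees are $O(\ln n)$ and no pair of variables carries three constraints. We merge double constraints into one.

\stmt{Lemma 4}Almost surely, every vertex has a star distribution.

{\bf Proof:} Let $v$ have $j=O(\ln n)$ parents. Let $T_i$ be the set of allowed pairs $(z,a)$, where $z$ is a value of $v$ and $a$ is a value of the $i$th parent. Its expected density $\rho_i$ is at least a positive constant. Write $z\sim a$ for an allowed pair, and put $\epsilon=d^{-1/3}$. Almost surely, the following hold at every vertex.

(a) Every row and column of $T_i$ has density $(1\pm\epsilon)\rho_i$.

(b) For values $a,b$ of distinct parents $i,i'$, the set $\{z:z\sim a,b\}$ has density $(1\pm\epsilon)\rho_i\rho_{i'}$.

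(c) For any at most four values $a_1,a_2,\dots$ of at most two parents, the density $\rho(a_1,a_2,\dots)$ of the values $z$ compatible with all of them is at least a positive constant.

\noindent For Model RD this follows from the Chernoff bound and a union bound over polynomially many events. Each event involves at most four original constraints. Conditioning these on their sizes costs a polynomial factor, and gives the same conclusion for Model RB.

All averages below are uniform. Divide each row of the indicator of $T_i$ by its density, and call the result $w_i^0(z,a)$. Then $\E_aw_i^0=1$ and $\E_zw_i^0=1+\theta_i(a)$, where $\theta_i=O(\epsilon)$ has mean zero. Put
\[
w_i(z,a)=w_i^0(z,a)-\E_{a'}\Big[(\theta_i(a)-\theta_i(a'))\frac{{\bf 1}[z\sim a,a']}{\rho(a,a')}\Big].
\]
The subtracted term averages to 0 over $a$, by antisymmetry, and to $\theta_i(a)$ over $z$. So $\E_aw_i=\E_zw_i=1$, and $w_i=(1+O(\epsilon)){\bf 1}_{T_i}/\rho_i$.

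For $i<i'$, the function $\theta(a,b)=\E_z[w_i(z,a)w_{i'}(z,b)]-1$ is $O(\epsilon)$ by (b), and has mean zero in each argument. We cancel it with a signed correction of the kind used in design theory [12]:
\[
\gamma_{ii'}(z,a,b)=\E_{a',b'}\Big[\big(\theta(a,b)-\theta(a',b)-\theta(a,b')+\theta(a',b')\big)\frac{{\bf 1}[z\sim a,a',b,b']}{\rho(a,a',b,b')}\Big].
\]
This is $O(\epsilon)$ and vanishes unless $z\sim a,b$. Moreover, $\E_a\gamma_{ii'}=\E_b\gamma_{ii'}=0$ and $\E_z\gamma_{ii'}=\theta(a,b)$. Consider the function
\[
\prod_iw_i-\sum_{i<i'}\gamma_{ii'}\prod_{l\ne i,i'}w_l .
\]
It is supported on allowed tuples, and it is nonnegative because $\epsilon j^2\to0$. Its average over all the parents is 1. Its average over $z$ and all parents other than $i,i'$ is $(1+\theta)-\theta=1$. So it is the density of a star distribution. \done

Theorem 2 now follows from Theorem 3 and Lemmas 3 and 4.

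\sect{4. Forced Satisfiable Instances and Graph Coloring}
A forced satisfiable instance [23, 25, 26] is generated by choosing a hidden assignment $t$ and rejecting every constraint that $t$ violates. In Model RD this is the same as drawing an ordinary instance and then allowing the pairs used by $t$. Allowing more pairs preserves a satisfying pseudo-expectation, so Theorem 2 has the following consequence.

\stmt{Corollary 1}A forced satisfiable instance of binary Model RD can be generated together with a functional that is independent of the hidden assignment and is almost surely a satisfying pseudo-expectation of degree $n^{1-o(1)}$.

\smallskip
Thus, at any density, a feasible point of this relaxation may carry no information about $t$.

For bounded degree, Theorem 3 gives linear bounds. We use two standard facts about a random $\Delta$-regular graph with $\Delta\ge3$ fixed (see [22] for the model). For each fixed $g$, it almost surely has at most $\ln n$ cycles of length at most $g$. For each $\gamma>0$ there is $\delta'>0$ such that, almost surely,
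\begin{equation}\label{regular}
\text{every set of $v\le\delta'n$ vertices has excess at most $\gamma v$.}
\end{equation}

\stmt{Theorem 4}Let $q\ge3$ and $3\le\Delta\le(q-1)^2$. There is $\delta>0$ such that the $q$-coloring problem of a random $\Delta$-regular graph is almost surely satisfied by a pseudo-expectation of degree $\lfloor\delta n\rfloor$.

{\bf Proof:} Color the graph properly with $\Delta+1$ colors, and orient each edge towards its larger color. Then $|\dn v|\le M=(\Delta+1)^\Delta$ for every $v$. So (\ref{regular}) with $\gamma=1/(16M)$ gives (\ref{sparse}) with $s_0=\delta'n/M$.

To obtain a star distribution, give $v$ a uniform color $z$. List each of the other $q-1$ colors $q-1$ times, shuffle the list, and give its first entries to the parents of $v$. Two entries agree with probability
\[
\frac{q-2}{(q-1)^2-1}=\frac1q .
\]
By symmetry among the colors, any two parents are therefore independent and uniform. Theorem 3 applies. \done

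The graph is almost surely not $q$-colorable if $q(1-1/q)^{\Delta/2}<1$ (see [15]). Hence Theorem 4 gives unsatisfiable examples for every $q\ge5$, and for large $q$ it covers all $\Delta$ from about $2q\ln q$ to $(q-1)^2$. Degree two refutes colorability once $\Delta$ exceeds about $4q^2$ [3].

Some color class has pseudo-expected size at least $n/q$. So SoS of linear degree also cannot certify that the independence number is below $n/(1+\lceil\sqrt\Delta\,\rceil)$. The eigenvalue bound is about $2n/\sqrt\Delta$.

\sect{5. Asymptotically Optimal Lower Bounds for Max-Cut}
For $x\in\{\pm1\}^n$, let ${\rm cut}(x)$ be the fraction of edges $uv$ with $x_u\ne x_v$. On a random $\Delta$-regular graph its maximum is $\frac12+(P_*+o_\Delta(1))/\sqrt\Delta$, where $P_*\approx0.7632$ [7]. By Friedman's theorem [10], degree two certifies the upper bound $\frac12+\sqrt{\Delta-1}/\Delta+o(1)$.

\stmt{Theorem 5}For every $\epsilon>0$ and every sufficiently large $\Delta$, there is $\delta>0$ with the following property. A random $\Delta$-regular graph almost surely has a pseudo-expectation of degree $\lfloor\delta n\rfloor$ on $\{\pm1\}^n$ such that
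\[
\pE\,{\rm cut}(x)\ge\frac12+\frac{1-\epsilon}{\sqrt\Delta}.
\]

To reach the constant 1, we let each vertex act many times. Fix $L\ge1$ and a graph $G$ of maximum degree at most $\Delta$ and girth greater than $2L+2$. The nodes are now the pairs $(v,\ell)$ with $0\le\ell\le L$. The order is generated by $(u,\ell-1)<(v,\ell)$, where $u=v$ or $u$ is a neighbor of $v$. For $a=(v,\ell)$ with $\ell\ge1$, and a neighbor $u$ of $v$, put
\[
K_a=\dn(v,\ell-1),\qquad B_{a,u}=\dn(u,\ell-1)\setminus K_a .
\]
The {\it branch} $B_{a,u}$ consists of the nodes $(w,\ell-{\rm dist}(v,w))$, where $w$ is within distance $\ell$ of $v$ in the direction of $u$. The set $\dn a$ is the disjoint union of $\{a\}$, $K_a$ and the branches.

\stmt{Definition 4}The weights are {\it balanced} if $\sum_{x_a}\phi_a=1$ for all nodes at time 0, and the following holds for every later node $a=(v,\ell)$. For each set $I$ of at most two neighbors of $v$, the sum of
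\[
\phi_a\prod_{u\notin I}\ \prod_{b\in B_{a,u}}\phi_b
\]
over $x_a$ and the variables of the branches $B_{a,u}$, $u\notin I$, is identically 1.

\smallskip
Apply this to the node $(u,\ell-1)$, with $I=\{v\}$ if $\ell\ge2$. We see that, for any values on $K_a$, the weights of $B_{a,u}$ form a probability distribution. We call it the {\it branch law}.

\stmt{Lemma 5}Given $L$ and $\Delta$, there are $g,\gamma,C>0$ with the following property. Suppose that $G$ has girth greater than $g$, that every set of $v\le N$ vertices has excess at most $\gamma v$, where $N\ge C$, and that the weights are balanced. Then Lemma 1 applies with $D=\lfloor N/C\rfloor$. Moreover, $\F$ contains every $\dn(v,\ell)$, and every $\dn\{(u,\ell),(v,\ell)\}$ with $uv$ an edge.

{\bf Proof:} Put $R=9(2L+1)$, $R'=R+2L$ and $M=(\Delta+1)^L$. Take $g=R'+1$, $\gamma=1/(5MR')$ and $C=9MR'$.

A down-set $U$ is described by its {\it heights} $t_U(v)=\max\{\ell:(v,\ell)\in U\}$, with $t_U(v)=-1$ if $U$ has no node at $v$. Heights of neighbors differ by at most 1. Call $U$ {\it convex} if the following holds for every path $v_0,\dots,v_m$ with $2\le m\le R$:
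\[
\theta=\min(t_U(v_0),t_U(v_m))\ge0\quad\Longrightarrow\quad t_U(v_i)\ge\min(\theta+1,L)\ \text{ for }0<i<m .
\]
Let $\F$ consist of the convex down-sets that have nodes at no more than $N/3$ vertices. It is closed under intersection. By the girth assumption it contains the sets named in the lemma.

{\it Condition (i).} Let $S$ be a nonempty set of at most $D$ vertices. Repeatedly add any non-backtracking walk of length at most $R'$ whose ends are in the current set and whose interior is nonempty and outside it. Each step adds fewer than $R'$ vertices and raises the excess by at least 1. After $2|S|$ steps we would have at most $3R'|S|$ vertices and excess at least $|S|$, which is impossible. So we stop at a set $S'$ with $|S'|\le3R'|S|$.

We claim that $\dn(S'\times\{L\})$ is convex, and hence lies in $\F$. Take a path of length at most $R$ whose ends are within distance $L$ of $S'$. Extend it at both ends by shortest paths to $S'$, and cancel all backtracking. The resulting walk lies in $S'$. So each interior vertex of the original path lies in $S'$ or on one of the two shortest paths. In the latter case it is strictly closer to $S'$ than the corresponding end. This proves the claim.

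{\it Condition (ii).} Let $X=U\cup T$ with $U,T\in\F$, and let $V\supsetneq X$ be a down-set with nodes at no more than $N$ vertices. As in Theorem 3, it suffices to delete one maximal node of $V\setminus X$ without changing the sum.

Put $Y=\{y:t_V(y)>t_X(y)\}$, and compare vertices by their heights in $V$. A higher neighbor of a vertex of $Y$ is again in $Y$. Let $A$ be the set of vertices of $Y$ with no higher neighbor. Take the graph induced on $Y$. For each edge $yz$ with $y\in Y$, $z\notin Y$ and $t_V(z)\ge0$, attach a new leaf to $y$, red if $t_U(z)=t_V(z)$ and blue otherwise. Repeatedly delete any uncolored vertex whose only remaining edge leads to a higher vertex. Call the result $\Gamma$.

Suppose that some $v\in A$ has degree at most 2 in $\Gamma$, and let $a=(v,t_V(v))$. If $a$ is at time 0, it can be deleted at once. Otherwise, consider a neighbor $u$ whose edge to $v$ was lost. The deleted vertices behind $u$ form a tree inside $Y$, in which heights drop by exactly 1 at each step, and which has no other neighbor of nonnegative height. So $B_{a,u}$ is disjoint from $X$, and the only node of $V$ outside $B_{a,u}$ that lies above a node of $B_{a,u}$ is $a$. This holds for all but at most two branches. By Definition 4, summing over $x_a$ and these branches gives 1. The same is true without the node $a$, since each branch law has mass 1. Hence $a$ can be deleted.

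Otherwise every vertex of $A$ is a fork. Every uncolored vertex of degree 2 then has a higher neighbor in $\Gamma$, so a run of such vertices has at most $2L$ members. Consequently, a walk as in Lemma 2 has length at most $R$ and corresponds to a path in $G$. If a red leaf comes from the edge $yz$, then
\[
t_U(y)\le t_V(y)-1\le t_V(z)=t_U(z),\qquad t_U(y)<L,\qquad t_U(z)\ge0 .
\]
So a path between two red leaves contradicts the convexity of $U$ at its lower end. The same holds for blue leaves and $T$. By Lemma 2, the uncolored part of $\Gamma$ has excess at least $|A|/4$. Each of its vertices is within distance $L$ of $A$, so it has at most $\min(N,M|A|)$ vertices. As $\gamma<1/(4M)$, this is a contradiction. \done

It remains to choose the weights. The variable of the node $(v,\ell)$ will be a number $z_v^\ell\in\{\pm\sqrt{\ell+1}\}$. Put $z_v^{-1}=0$ and $\xi_v^\ell=z_v^\ell-z_v^{\ell-1}$. Given $z_v^{\ell-1}$, there is exactly one law for $z_v^\ell$ with mean $z_v^{\ell-1}$. Under this law $\xi_v^\ell$ takes two values and has mean 0 and variance 1. We call it the {\it standard law}.

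\stmt{Lemma 6}Fix $L$ and $0<c<1$, and let the implied constants depend only on these. For large $\Delta$ there are balanced weights such that each $\xi_v^0$ has the standard law, and each $a=(v,\ell)$ with $\ell\ge1$ has the following properties.

(a) Given any values on $K_a$, the increment $\xi_v^\ell$ has the standard law.

(b) Given any values on $K_a$ and on one branch, each probability in the law of $\xi_v^\ell$ is within a factor $1+O(\Delta^{-1/2})$ of its standard value.

(c) Given any values on $K_a$, all but $O(1)$ neighbors $u$ satisfy
\[
\E[\xi_v^\ell\xi_u^{\ell-1}]=-c\Delta^{-1/2}+O(\Delta^{-1}),
\]
and for the other neighbors this expectation is 0.

\noindent Here the laws are those defined by the weights of the nodes of $\dn a$ that are not held fixed.

{\bf Proof:} We use induction on $\ell$. Fix the values on $K_a$, and let $\pi_u$ be the law of $\xi_u^{\ell-1}$ under the branch law. By (b) for the node $(u,\ell-1)$, or directly if $\ell=1$, it is within a factor $1+O(\Delta^{-1/2})$ of the standard law determined by $z_u^{\ell-2}$. So it can be coupled to a variable $y_u$ with exactly that standard law, in such a way that the two differ with probability $O(\Delta^{-1/2})$.

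Divide the neighbors into at most two classes according to $z_u^{\ell-2}$. Discard a class if it has fewer than $N_0$ members, where $N_0$ is a large constant. Let the remaining classes have sizes $N_j$, and let $\beta$ be the column vector with entries $\beta_j=\sqrt{N_j/\Delta}$. Then $\|\beta\|\le1$.

Draw $\xi=\xi_v^\ell$ from the standard law, and draw a vector $\zeta$ of independent uniform signs. Put
\[
\mu=c\big(-\xi\beta+(I-\beta\beta^{T})^{1/2}\zeta\big).
\]
This vector is bounded, and has mean 0 and covariance matrix $c^2I$. Given $\xi$ and $\zeta$, draw the $y_u$ of each class exchangeably, and independently of the other class, so that their sum $S_j$ has
\[
\text{mean }\mu_j\sqrt{N_j}\quad\text{and variance }(1-c^2)N_j .
\]
This is possible if $N_0$ is large. Indeed, rounding the mean at random to the two nearest possible sums gives variance $O(1)$. Independent draws with the prescribed mean give variance $N_j(1+O(N_j^{-1/2}))$. A mixture of the two gives any variance in between.

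Without the conditioning, $\E S_j=0$, $\E S_j^2=N_j$ and $\E S_jS_{j'}=0$ for $j\ne j'$. By exchangeability each $y_u$ has mean 0, and hence has its standard law. It follows that distinct $y_u$ are uncorrelated. Since they take only two values, they are pairwise independent. Also,
\begin{equation}\label{drift}
\E[y_u\mid\xi]=-c\,\xi\beta_j/\sqrt{N_j}=-c\,\xi/\sqrt\Delta .
\end{equation}
Now generate each $\xi_u^{\ell-1}$ from $y_u$ through its coupling, independently for different $u$. For discarded neighbors, draw $\xi_u^{\ell-1}$ independently from $\pi_u$. Let $P$ be the resulting joint law of $\xi$ and all the $\xi_u^{\ell-1}$, and set
\[
\phi_a=P\big(\xi,(\xi_u^{\ell-1})_u\big)\Big/\prod_u\pi_u(\xi_u^{\ell-1}).
\]
Under $P$, the $\xi_u^{\ell-1}$ have laws $\pi_u$ and are pairwise independent. This is exactly the condition of Definition 4. Property (a) holds by construction.

By (\ref{drift}), the joint law of $\xi$ and $y_u$ has density $1-c\,\xi y_u/\sqrt\Delta$ with respect to the product of its marginals. This gives (b), with a constant that does not grow during the induction. It also gives $\E[\xi\xi_u^{\ell-1}]=-c\Delta^{-1/2}\E[y_u\xi_u^{\ell-1}]$, and $\E[y_u\xi_u^{\ell-1}]=1+O(\Delta^{-1/2})$. This proves (c). \done

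{\bf Proof of Theorem 5:} Choose $L$ and $c$ with $cL/(L+1)>1-\epsilon/2$, and let $\Delta$ be large. Delete one edge from each cycle of length at most $g$. Almost surely only $O(\ln n)$ edges are lost, and by (\ref{regular}) the remaining graph satisfies the hypotheses of Lemma 5 with $N=\delta'n$. With the weights of Lemma 6 we obtain a pseudo-expectation of linear degree. Define
\[
x_v=\frac{z_v^L}{\sqrt{L+1}}=\frac1{\sqrt{L+1}}\sum_{\ell=0}^L\xi_v^\ell\in\{\pm1\}.
\]
For a remaining edge $uv$, we evaluate each term $\pE[\xi_v^\ell\xi_u^{\ell'}]$ with $\ell'\le\ell$, using the down-sets named in Lemma 5.

If $\ell'\le\ell-2$, then $\xi_u^{\ell'}$ is determined by the values on $K_{(v,\ell)}$, and the term is 0 by (a). If $\ell'=\ell-1$, the term is given by (c). If $\ell'=\ell\ge1$, condition on the values on $\dn\{(u,\ell-1),(v,\ell-1)\}$. The two increments are then independent, and by (b) each has mean $O(\Delta^{-1/2})$. So the term is $O(\Delta^{-1})$. If $\ell'=\ell=0$, it is 0.

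Each edge has $2L$ terms with $|\ell-\ell'|=1$. The exceptional neighbors in (c) make up an $O(1/\Delta)$ fraction of all neighbors. So the average of $\pE[x_ux_v]$ over the remaining edges is
\[
-\frac{2cL}{(L+1)\sqrt\Delta}+O(\Delta^{-1}).
\]
An edge contributes $(1-\pE[x_ux_v])/2$ to the cut, and this is nonnegative for the deleted edges. The theorem follows. \done

\sect{6. Conclusions}
We have shown that sparse random binary CSPs can be hard for SoS at linear or nearly linear degree. Above its exact threshold, binary Model RB/RD is therefore hard for semidefinite reasoning as well as for resolution. For Max-Cut on random regular graphs of large degree, linear degree gives no gain in the leading constant over a single eigenvalue computation.

The constructions also show what SoS fails to see. The weights of Section 3 describe a greedy algorithm, and those of Section 5 describe a local message-passing algorithm. Each has one extra ability: it may replace the law of its inputs by any law with the same pairwise marginals. In Max-Cut, this ability allows the increments to take two values where a real algorithm would see Gaussian sums.

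Several questions remain. We do not know whether the degree in Theorem 2 can be made linear. Theorem 4 leaves a factor of four in $\Delta$, which a version of Lemma 6 for hard constraints might remove. Finally, Corollary 1 concerns one family of relaxations, and it does not show that forced satisfiable instances define a one-way function.

\sect{References}
{\small
\begin{enumerate}\setlength{\itemsep}{0pt}
\item M. Alekhnovich and A. Razborov. Lower bounds for polynomial calculus: non-binomial case. In: {\it Proc.\ FOCS 2001}.
\item A. Bandeira, J. Banks, D. Kunisky, C. Moore and A. Wein. Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. In: {\it Proc.\ COLT 2021}.
\item J. Banks, R. Kleinberg and C. Moore. The Lov\'asz theta function for random regular graphs and community detection in the hard regime. {\it SIAM Journal on Computing}, 48, 2019.
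\item B. Barak, S. O. Chan and P. Kothari. Sum of squares lower bounds from pairwise independence. In: {\it Proc.\ STOC 2015}.
\item S. Benabbas, K. Georgiou, A. Magen and M. Tulsiani. SDP gaps from pairwise independence. {\it Theory of Computing}, 8, 2012.
\item J. Conneryd, S. F. de Rezende, J. Nordstr\"om, S. Pang and K. Risse. Graph colouring is hard on average for polynomial calculus and Nullstellensatz. In: {\it Proc.\ FOCS 2023}.
\item A. Dembo, A. Montanari and S. Sen. Extremal cuts of sparse random graphs. {\it Annals of Probability}, 45, 2017.
\item A. El Alaoui, A. Montanari and M. Sellke. Local algorithms for maximum cut and minimum bisection on locally treelike regular graphs of large degree. {\it Random Structures and Algorithms}, 63, 2023.
\item M. \'Emery. On the Az\'ema martingales. {\it S\'eminaire de Probabilit\'es XXIII}, 1989.
\item J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. {\it Memoirs of the AMS}, 195, 2008.
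\item M. Ghosh, F. G. Jeronimo, C. Jones, A. Potechin and G. Rajendran. Sum-of-squares lower bounds for Sherrington--Kirkpatrick via planted affine planes. In: {\it Proc.\ FOCS 2020}.
\item J. E. Graver and W. B. Jurkat. The module structure of integral designs. {\it Journal of Combinatorial Theory A}, 15, 1973.
\item D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. {\it Theoretical Computer Science}, 259, 2001.
\item C. Jones, A. Potechin, G. Rajendran, M. Tulsiani and J. Xu. Sum-of-squares lower bounds for sparse independent set. In: {\it Proc.\ FOCS 2021}.
\item G. Kemkes, X. P\'erez-Gim\'enez and N. Wormald. On the chromatic number of random $d$-regular graphs. {\it Advances in Mathematics}, 223, 2010.
\item P. Kothari, R. Mori, R. O'Donnell and D. Witmer. Sum of squares lower bounds for refuting any CSP. In: {\it Proc.\ STOC 2017}.
\item P. Kothari, A. Potechin and J. Xu. Sum-of-squares lower bounds for independent set on ultra-sparse random graphs. In: {\it Proc.\ STOC 2024}.
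\item S. Mohanty, P. Raghavendra and J. Xu. Lifting sum-of-squares lower bounds: degree-2 to degree-4. In: {\it Proc.\ STOC 2020}.
\item A. Potechin and J. Xu. Sum-of-squares lower bounds for coloring random graphs. In: {\it Proc.\ STOC 2025}.
\item J. Romero and L. Tun\c{c}el. Graphs with large girth and chromatic number are hard for Nullstellensatz. {\it SIAM Journal on Discrete Mathematics}, 38, 2024.
\item G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In: {\it Proc.\ FOCS 2008}.
\item N. Wormald. Models of random regular graphs. In: {\it Surveys in Combinatorics}, 1999.
\item K. Xu, F. Boussemart, F. Hemery and C. Lecoutre. A simple model to generate hard satisfiable instances. arXiv:cs/0509032, 2005.
\item K. Xu and W. Li. Exact phase transitions in random constraint satisfaction problems. {\it Journal of Artificial Intelligence Research}, 12:93--103, 2000.
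\item K. Xu and W. Li. Many hard examples in exact phase transitions with application to generating hard satisfiable instances. arXiv:cs/0302001, 2003.
\item G. Zhou. Hiding solutions in model RB: forced instances are almost as hard as unforced ones. arXiv:2103.06649, 2021.
\end{enumerate}}

\sect{Appendix}
Here we prove Lemma 3. Put $\lambda=\frac12\ln\Delta$, $\chi=\lceil3\Delta/\lambda\rceil$ and $\tau=\chi e^{-\lambda}/2$. We color the vertices in order of index with the colors $1,\dots,\chi,\infty$, exposing at each step the edges from the current vertex $v$ to earlier vertices.

Suppose that the class of a finite color currently has at most $2n/\chi$ members. Then $v$ has no neighbor in it with probability at least $e^{-\lambda}$. Declare the color {\it available} if this happens and an independent coin succeeds, where the coin is chosen to make the total probability exactly $e^{-\lambda}$. For a larger class, use a coin of probability $e^{-\lambda}$ alone. If at least $\tau$ colors are available, give $v$ a uniformly random one of them. Otherwise give it the color $\infty$.

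The colors of different vertices are independent, and each finite color has probability at most $1/\chi$. So almost surely no finite class exceeds $2n/\chi$, and then every finite class is an independent set. Orient each edge towards its larger color, breaking ties by index. On a path that moves from children to parents, the colors then form an {\it admissible} sequence: some copies of $\infty$, followed by strictly decreasing finite colors.

Condition on the past and on the presence of $h$ specified edges from $v$ to earlier vertices. The colors are still available independently, each with probability at most $e^{-\lambda}$, and with equality for at least $\chi-h$ of them. So $v$ receives a given finite color with probability at most $e^{-\lambda}/\tau=2/\chi$. If $Z$ is the number of available colors, then $v$ receives $\infty$ with probability at most
\[
2^\tau\,\E2^{-Z}\le2^{\tau+h}(1-e^{-\lambda}/2)^{\chi}\le2^he^{-\tau/4}.
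\]
Put $\pi(i)=2/\chi$ for finite $i$, and $\pi(\infty)=e^{-\tau/4}$. Multiplying these bounds over the vertices, the probability that $m$ specified edges are present and that specified vertices $v$ have specified colors $i_v$ is at most
\begin{equation}\label{colors}
(2\Delta/n)^m\prod_v\pi(i_v).
\end{equation}
Let $\Lambda$ be the sum of $\prod_j2e\Delta\pi(i_j)$ over all admissible sequences $(i_j)$, including the empty one. Since $\Delta e^{-\tau/4}\to0$, for large $n$ we have
\[
\Lambda\le2(1+4e\Delta/\chi)^\chi=\exp\Big(O\Big(\frac{\Delta\ln\ln\Delta}{\ln\Delta}\Big)\Big)=n^{o(1)} .
\]

Suppose now that $|S|=s\ge1$ and $\ex(\dn S)>s/16$. Put $k=\lfloor s/16\rfloor+1$ and $t=s+k$, so that $t\le2s$ and $t\le17k$. For each vertex of $\dn S\setminus S$, choose an arc to a child in $\dn S$. This gives a forest rooted at $S$, which leaves out at least $t$ edges of $\dn S$. List $t$ of these edges, in any of the $t!$ orders. Starting from $S$, reach their $2t$ endpoints in turn by paths in the forest. Each path may be empty. It starts at a vertex already present and continues through new vertices, whose colors form an admissible sequence.

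We bound the expected number of such structures. If the paths have $l$ new vertices in total, there are at most $n^l$ choices for these vertices and at most $(s+l)^{2t}\le(2t)!\,e^{s+l}$ choices for the starting points. The structure has $l+t$ distinct edges. Sum (\ref{colors}) over the lengths and colors of the paths, and divide by $t!$. The probability that the finite classes are independent and such a set $S$ exists is then at most
\[
\binom ns e^s\,\frac{(2t)!}{t!}\Big(\frac{2\Delta}n\Big)^t\Lambda^{2t}
\le\Big(\frac{e^2n}s\Big)^s\Big(\frac{4t\Delta\Lambda^2}n\Big)^t
\le\Big(\frac{Ks}n\Big)^k,
\]
where $K=(8e^2\Delta\Lambda^2)^{17}=n^{o(1)}$. Take $s_0=n/(K\ln n)$. Each value of $k$ arises from at most 16 values of $s$. So the sum over $s\le s_0$ is at most $16\sum_{k\ge1}(\ln n)^{-k}=o(1)$, which proves Lemma 3. \done

\end{document}
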